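# A ZFC solution to a problem of Erdős and Hajnal on $\aleph_{\omega+1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that $\aleph_{\omega+1}\nrightarrow(\aleph_{\omega+1},(3)_{\aleph_0})^2$. This solves Problem 5 of the 1971 list of Erdős and Hajnal. More generally, $\lambda^+\nrightarrow(\lambda^+,(3)_{\operatorname{cf}\lambda})^2$ holds for every singular cardinal $\lambda$ that is not a fixed point of the aleph function, and for every singular $\lambda$ with $\operatorname{pp}(\lambda)=\lambda^+$. The proof combines merging walks on ordinals, club guessing and scales.

## 1. Introduction

Let $\chi,\theta$ be infinite cardinals. The relation $\chi\nrightarrow(\chi,(3)_\theta)^2$ says that some coloring $[\chi]^2\to\theta$ has no $0$-homogeneous set of size $\chi$ and no monochromatic triangle in a nonzero color. Equivalently:

> there are $\theta$ triangle-free graphs on $\chi$ such that every subset of $\chi$ of size $\chi$ contains an edge of one of them.

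For a singular cardinal $\lambda$, consider the statement
$$(*)_\lambda\qquad\qquad \lambda^+\nrightarrow(\lambda^+,(3)_{\operatorname{cf}\lambda})^2 .$$

### Previous results

By work of Erdős, Hajnal and Rado [5], $2^\lambda=\lambda^+$ implies $(*)_\lambda$; see [4, Theorem 20.2]. The relation also holds trivially if $2^{\operatorname{cf}\lambda}>\lambda$. Erdős and Hajnal [3, Problem 5] asked whether $(*)_{\aleph_\omega}$ can be proved without GCH. Komjáth [7] surveys their list.

The best previous results are due to Garti, Hayut and Shelah [6]. They derived $(*)_\lambda$ from a stick principle, and also from pcf assumptions combined with instances of GCH below $\lambda$. Starting from large cardinals, they showed that $(*)_\lambda$ is consistent with $\lambda$ being a strong limit and $2^\lambda>\lambda^+$, even for $\lambda=\aleph_\omega$. They left the ZFC problem open. They asked whether the positive relation is consistent at a strong limit singular cardinal, and whether it can be forced at $\aleph_\omega$.

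### The new result

**Main Theorem (ZFC).** *Let $\lambda$ be a singular cardinal such that either*

- *(a) $\lambda<\aleph_\lambda$, or*
- *(b) $\operatorname{pp}(\lambda)=\lambda^+$.*

*Then $\lambda^+\nrightarrow(\lambda^+,(3)_{\operatorname{cf}\lambda})^2$. In particular,*
$$\aleph_{\omega+1}\nrightarrow(\aleph_{\omega+1},(3)_{\aleph_0})^2 .$$

Part (a) solves the problem of Erdős and Hajnal. It answers the question of [6] negatively at $\aleph_\omega$, and at every singular cardinal that is not a fixed point. Part (b) contains the classical theorem, since $2^\lambda=\lambda^+$ implies $\operatorname{pp}(\lambda)=\lambda^+$.

We do not decide $(*)_\lambda$ for fixed points with $\operatorname{pp}(\lambda)>\lambda^+$. Nor do we treat the variant [4, Problem 20.1], in which the underlying set has size $\aleph_\omega^{\aleph_0}$.

### Method

The starting point is the mechanism by which Rinot [9], extending work of Eisworth, transforms rectangles into squares. Walks that start in two unrelated sets are made to share a final segment. Reflection then produces a pair whose walk passes through a prescribed ordinal. Club guessing and a scale make this work at the successor of a singular cardinal.

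We use shared final segments to exclude triangles. If one walk is a final segment of another and both have the same length, then they are equal, so they cannot carry different labels. Section 2 turns this into countably many triangle-free graphs associated with the successor of a regular cardinal. Section 3 lifts these graphs to $\lambda^+$, subject to a club-guessing property. Sections 4 and 5 prove that property in cases (a) and (b).

Walks, and their labeling by a partition into stationary sets, are due to Todorcevic [12]. Triangle-free graphs are also lifted coordinatewise in [6]. The club-shrinking and interleaving arguments in Section 4 adapt standard arguments of Shelah [11].

### Quoted facts

A set $\mathfrak a$ of regular cardinals is *progressive* if $|\mathfrak a|<\min\mathfrak a$. Facts F1–F3 are due to Shelah [11]; see also [1].

**F1.** If $\rho$ is singular, there is a set $\mathfrak c$ of regular cardinals, cofinal in $\rho$ and of order type $\operatorname{cf}\rho$, such that $\prod\mathfrak c$ carries a *scale*: a sequence of length $\rho^+$ that is increasing and cofinal modulo bounded sets. If $\operatorname{cf}\rho>\omega$, one can take $\mathfrak c=\{\chi^+:\chi\in C\}$ for some club $C\subseteq\rho$ of cardinals.

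**F2.** If $\mathfrak a$ and $\mathfrak c\subseteq\operatorname{pcf}(\mathfrak a)$ are progressive, then $\operatorname{pcf}(\mathfrak c)\subseteq\operatorname{pcf}(\mathfrak a)$.

**F3.** If $\mathfrak a$ is progressive and $\chi\in\operatorname{pcf}(\mathfrak a)$, there is $\mathfrak b\subseteq\mathfrak a$ such that $\prod\mathfrak b$ has cofinality $\chi$ in the pointwise order and $\chi\notin\operatorname{pcf}(\mathfrak a\setminus\mathfrak b)$.

**F4** (Shelah's theorem on the approachability ideal [10, §1]; see also [2]). Let $\lambda$ be singular and let $\sigma<\lambda$ be an infinite cardinal. There are sets $a_\gamma\subseteq\gamma$ of size at most $\sigma$, for $\gamma<\lambda^+$, with the following property. For stationarily many $\epsilon<\lambda^+$ there is a cofinal $x\subseteq\epsilon$ of order type $\sigma^+$ all of whose proper initial segments belong to $\{a_\gamma:\gamma<\epsilon\}$.

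**F5** (Milner and Rado [8]). If $\rho$ is an infinite cardinal, every ordinal below $\rho^+$ is a union of sets $K_n$ $(n<\omega)$ with $\operatorname{otp}(K_n)\le\rho^n$, in ordinal exponentiation.

## 2. Triangle-free graphs from walks

Throughout this section, $\mu$ is a regular uncountable cardinal, $\kappa=\mu^+$, and $S=\{\epsilon<\kappa:\operatorname{cf}\epsilon=\mu\}$. A subset of $\kappa$ is *small* if it has size less than $\mu$. If $X$ is small and $\epsilon\in S$, then $X\cap\epsilon$ is bounded in $\epsilon$.

Fix the following objects.

- For $0<\tau<\kappa$, a set $C_\tau\subseteq\tau$. We take $C_{\alpha+1}=\{\alpha\}$, and for limit $\tau$ we take a club in $\tau$ of order type $\operatorname{cf}\tau$. Thus $C_\tau\cap z$ is small for every $z<\tau$.
- For $\eta<\kappa$, an injection $e_\eta:\eta\to\mu$. For $\nu<\mu$, let $R_{\eta,\nu}=\{\alpha<\eta:e_\eta(\alpha)<\nu\}$. This set is small.
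- A function $h:\kappa\to\mu\times\mu$ that takes each value on a stationary subset of $S$.

### Walks

For $z\le\tau<\kappa$, the *walk* $w(z,\tau)$ is the finite decreasing sequence $\langle\tau_0,\dots,\tau_k\rangle$ given by
$$\tau_0=\tau,\qquad \tau_{j+1}=\min(C_{\tau_j}\setminus z),\qquad \tau_k=z.$$
We say that it has $k$ steps.

A set $N\subseteq\kappa$ is *walk-closed* if it is small, it has a largest element, and for all $\delta<\tau$ in $N$,
$$C_\tau\cap\delta\subseteq N\quad\text{and}\quad\min(C_\tau\setminus\delta)\in N.$$
For such $N$ and $z\le\max N$, put
$$\pi_N(z)=\min(N\setminus z),\qquad w_N(z)=w(z,\pi_N(z)).$$

**Lemma 2.1.**

1. *Every small set is contained in a walk-closed set.*
2. *If $N$ is walk-closed and $z\le\tau\in N$, then $w_N(z)$ is a final segment of $w(z,\tau)$.*
3. *If $N$ is walk-closed, $\epsilon\in S$ and $\epsilon\le\max N$, then there is $\zeta<\epsilon$ such that $w_N(\epsilon)$ is an initial segment of $w_N(z)$ whenever $\zeta<z\le\epsilon$.*

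*Proof.* (1) Add a largest element and close under the two requirements in $\omega$ steps. The largest element does not change. The result is small because $\mu$ is regular and uncountable.

(2) Let $\delta=\pi_N(z)$ and argue by induction on $\tau\in N\setminus\delta$. The case $\tau=\delta$ is trivial. If $\tau>\delta$, then
$$C_\tau\cap[z,\delta)\subseteq N\cap[z,\delta)=\emptyset.$$
So the next point of $w(z,\tau)$ is $\min(C_\tau\setminus\delta)$. This point lies in $N\cap[\delta,\tau)$, and the induction hypothesis applies to it.

(3) Choose $\zeta<\epsilon$ above $N\cap\epsilon$, and above $C_\tau\cap\epsilon$ for each of the finitely many $\tau>\epsilon$ on $w_N(\epsilon)$. If $\zeta<z\le\epsilon$, then $\pi_N(z)=\pi_N(\epsilon)$, and $\min(C_\tau\setminus z)=\min(C_\tau\setminus\epsilon)$ for each such $\tau$. ∎

For $X,Y\subseteq\kappa$, write $X\lhd Y$ if $X\subseteq Y$ and, for every $\epsilon\in S$, there are $\eta<\epsilon$ and $\nu<\mu$ with
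$$X\cap\epsilon\subseteq R_{\eta,\nu}\subseteq Y .$$
This relation will let us reflect without assumptions on cardinal arithmetic.

**Lemma 2.2.** *For every small $X$ there is a small $X^*$ such that $X\lhd Y$ whenever $X^*\subseteq Y\subseteq\kappa$.*

*Proof.* For each initial segment $I$ of $X$, including $X$ itself, let $\eta(I)=\sup\{\alpha+1:\alpha\in I\}$. Choose $\nu(I)<\mu$ with $I\subseteq R_{\eta(I),\nu(I)}$. Let $X^*$ be the union of the sets $R_{\eta(I),\nu(I)}$. There are fewer than $\mu$ of them, so $X^*$ is small. If $\epsilon\in S$, then $\eta(X\cap\epsilon)<\epsilon$, as required. ∎

### The graphs

A *vertex* is a triple $v=(\xi_v,N_v,t_v)$, where $\xi_v<\mu$, the set $N_v$ is walk-closed, and $t_v:N_v\to\omega$. We write $y_v=\max N_v$, $\pi_v=\pi_{N_v}$ and $w_v=w_{N_v}$.

Let $c=(m,k,l)$ be a triple of natural numbers with $l\le k$. For vertices $u,v$, write $u\to_c v$ if all of the following hold:

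- $y_u<y_v$ and $\xi_u\ne\xi_v$;
- the walk $w_v(y_u)$ has exactly $k$ steps, say $w_v(y_u)=\langle\tau_0,\dots,\tau_k\rangle$;
- $t_v(\tau_0)=m$ and $h(\tau_l)=(\xi_u,\xi_v)$.

Let $G_c$ be the graph whose edges are the pairs $\{u,v\}$ such that $u\to_c v$ and no vertex $s$ satisfies both $s\to_c u$ and $s\to_c v$.

**Each $G_c$ is triangle-free.** The vertices of a triangle could be listed as $s,u,v$ with $y_s<y_u<y_v$. Then $s\to_c u$ and $s\to_c v$, so $\{u,v\}$ would not be an edge.

For a walk-closed set $N$ and a club $E\subseteq\kappa$, let
$$L(N,E)=\{\pi_N(\epsilon):\epsilon\in E\cap S,\ \epsilon\le\max N\}.$$
This is a subset of $N$.

**Theorem 2.3.** *For every set $\mathcal A$ of vertices there is a club $E\subseteq\kappa$ with the following property. Suppose that $u,v\in\mathcal A$ satisfy*
$$\xi_u\neq\xi_v,\qquad N_u\lhd N_v,\qquad t_u\text{ is not constant on }L(N_u,E).$$
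*Then $\mathcal A$ contains an edge of some $G_c$.*

*Proof.* **The club.** A *profile* is a tuple $p=(\xi,m,\eta,\nu)\in\mu\times\omega\times\kappa\times\mu$. A *realization* of $p$ is a pair $(x,\delta)$ such that
$$x\in\mathcal A,\quad\delta\in N_x,\quad\xi_x=\xi,\quad t_x(\delta)=m,\quad N_x\cap\delta\subseteq R_{\eta,\nu}.$$
Call $p$ *unbounded* if the ordinals $\delta$ occurring in its realizations are unbounded in $\kappa$, and *bounded* otherwise.

For each $\eta$ there are only $\mu$ profiles with third coordinate $\eta$. Hence there is a club $D\subseteq\kappa$ such that, for every $\epsilon\in D$ and every profile $p=(\xi,m,\eta,\nu)$ with $\eta<\epsilon$:

- (D1) if $p$ is bounded, every realization $(x,\delta)$ of $p$ has $\delta<\epsilon$;
- (D2) if $p$ is unbounded and $\zeta<\epsilon$, some realization $(x,\delta)$ of $p$ has $\zeta<\delta\le y_x<\epsilon$.

Let $E$ be the set of ordinals below $\kappa$ that are limit points of $D\cap S\cap h^{-1}\{q\}$ for every $q\in\mu\times\mu$. This is an intersection of $\mu$ clubs, so it is a club. Also $E\subseteq D$.

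**Two unbounded profiles.** Let $u,v$ be as in the statement. Choose $\epsilon_0,\epsilon_1\in E\cap S$, both at most $y_u$, such that the numbers
$$m_j=t_u(\pi_u(\epsilon_j))\qquad(j<2)$$
are different. Since $N_u\lhd N_v$, there are $\eta_j<\epsilon_j$ and $\nu_j<\mu$ with
$$N_u\cap\pi_u(\epsilon_j)=N_u\cap\epsilon_j\subseteq R_{\eta_j,\nu_j}\subseteq N_v .$$
Thus $(u,\pi_u(\epsilon_j))$ realizes the profile $p_j=(\xi_u,m_j,\eta_j,\nu_j)$. As $\pi_u(\epsilon_j)\ge\epsilon_j>\eta_j$, (D1) shows that $p_0$ and $p_1$ are unbounded.

**Choosing the edge.** Since $\max(\epsilon_0,\epsilon_1)\in E$, there is $\epsilon\in D\cap S$ with
$$\max(\eta_0,\eta_1)<\epsilon<\max(\epsilon_0,\epsilon_1),\qquad h(\epsilon)=(\xi_u,\xi_v).$$
Note that $\epsilon<y_u\le y_v$. Let $m=t_v(\pi_v(\epsilon))$, and let $l$ be the number of steps of $w_v(\epsilon)$. Let $\zeta<\epsilon$ be given by Lemma 2.1(3) for $N_v$ and $\epsilon$.

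Choose $j<2$ with $m_j\ne m$. By (D2), $p_j$ has a realization $(x,\delta)$ with $\zeta<\delta\le y_x<\epsilon$. Then
$$\xi_x=\xi_u,\qquad t_x(\delta)\neq m,\qquad N_x\cap\delta\subseteq N_v. \tag{1}$$

Let $k$ be the number of steps of $w_v(y_x)$, and let $c=(m,k,l)$. The walk $w_v(y_x)$ begins with $w_v(\epsilon)$. So $l\le k$, the walk starts at $\pi_v(\epsilon)$, and its point of index $l$ is $\epsilon$. Therefore $x\to_c v$.

**Verifying the edge.** Suppose that some vertex $s$ satisfies $s\to_c x$ and $s\to_c v$. Put $z=y_s$, so that $z<y_x<\epsilon$. If $z\le\zeta$, then $\pi_x(z)\le\delta$. Hence the following three cases are exhaustive.

*Case 1: $z>\zeta$.* The point of index $l$ on $w_v(z)$ is $\epsilon$. Since $s\to_c v$,
$$(\xi_s,\xi_v)=h(\epsilon)=(\xi_x,\xi_v).$$
So $\xi_s=\xi_x$, contradicting $s\to_c x$.

*Case 2: $\pi_x(z)=\delta$.* Then $s\to_c x$ gives $t_x(\delta)=m$, contradicting (1).

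*Case 3: $\pi_x(z)<\delta$.* By (1), $\pi_x(z)\in N_v$. By Lemma 2.1(2), $w_v(z)$ is a final segment of $w(z,\pi_x(z))=w_x(z)$. Both walks have $k$ steps, so they are equal. Applying $h$ to their point of index $l$ gives
$$(\xi_s,\xi_v)=(\xi_s,\xi_x).$$
This contradicts $\xi_x=\xi_u\neq\xi_v$.

So no such $s$ exists, and $\{x,v\}\subseteq\mathcal A$ is an edge of $G_c$. ∎

## 3. Lifting the graphs to $\lambda^+$

From now on $\lambda$ is singular and $\theta=\operatorname{cf}\lambda$. "For almost all $i$" means for all sufficiently large $i<\theta$, and $<^*$ and $\le^*$ are the corresponding relations between functions on $\theta$. A subset of a product is *dominating* if every member of the product is $<^*$-below one of its elements.

Let $\langle\mu_i:i<\theta\rangle$ be an increasing sequence of regular cardinals, cofinal in $\lambda$, with $\mu_0>\theta$. Put $\kappa_i=\mu_i^+$. We apply Section 2 to each $\mu_i$, and write $S_i$, $e^i_\eta$, $R^i_{\eta,\nu}$ and $G^i_c$ for the resulting objects. At coordinate $i$, the notions "small", "walk-closed", $\lhd$ and $L$ refer to $\mu_i$.

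**Lemma 3.1.** *For $\gamma<\lambda^+$ and $i<\theta$, let $X_{\gamma,i}\subseteq\kappa_i$ be small, and let $a_\gamma\subseteq\gamma$ have size less than $\mu_0$. Then there are ordinals $\xi_{\gamma,i}<\mu_i$ and walk-closed sets $N_{\gamma,i}\subseteq\kappa_i$ such that:*

- *(A1) $X_{\gamma,i}\subseteq N_{\gamma,i}$;*
- *(A2) if $\beta<\gamma$, then $\xi_{\beta,i}<\xi_{\gamma,i}$ and $N_{\beta,i}\lhd N_{\gamma,i}$ for almost all $i$;*
- *(A3) if $\beta\in a_\gamma$, then $N_{\beta,i}\subseteq N_{\gamma,i}$ for all $i$.*

*Proof.* We use recursion on $\gamma$. Fix an injection $b:\gamma\to\lambda$ and put
$$P_i=a_\gamma\cup\{\beta<\gamma:b(\beta)<\sup_{j<i}\mu_j\}.$$
Then $|P_i|<\mu_i$, and each $\beta<\gamma$ lies in $P_i$ for almost all $i$. Choose $\xi_{\gamma,i}<\mu_i$ above $\xi_{\beta,i}$ for all $\beta\in P_i$. By Lemmas 2.1(1) and 2.2, we can choose a walk-closed set
$$N_{\gamma,i}\supseteq X_{\gamma,i}\cup\bigcup_{\beta\in P_i}(N_{\beta,i})^* .$$
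These choices satisfy (A1)–(A3). ∎

Given such sets, we look for functions $t_{\gamma,i}:N_{\gamma,i}\to\omega$ with the following guessing property.

> **(G)** For every sequence of clubs $E_i\subseteq\kappa_i$ $(i<\theta)$ and all sufficiently large $\gamma<\lambda^+$, there are unboundedly many $i<\theta$ such that $t_{\gamma,i}$ is not constant on $L(N_{\gamma,i},E_i)$.

**Proposition 3.2.** *If (A2) and (G) hold, then $(*)_\lambda$ holds.*

*Proof.* Let $v_{\gamma,i}=(\xi_{\gamma,i},N_{\gamma,i},t_{\gamma,i})$. For each $i$ and $c$, define a graph $H_{i,c}$ on $\lambda^+$ by joining $\beta$ and $\gamma$ when $\{v_{\beta,i},v_{\gamma,i}\}$ is an edge of $G^i_c$. A triangle in $H_{i,c}$ would map to a triangle in $G^i_c$. So we have $\theta$ triangle-free graphs.

Let $A\subseteq\lambda^+$ have size $\lambda^+$. For each $i$, let $E_i$ be the club given by Theorem 2.3 for
$$\mathcal A_i=\{v_{\gamma,i}:\gamma\in A\}.$$
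By (G), choose $\beta\in A$ such that $t_{\beta,i}$ is not constant on $L(N_{\beta,i},E_i)$ for unboundedly many $i$. Choose $\gamma\in A$ above $\beta$. By (A2), one of these $i$ also satisfies $\xi_{\beta,i}<\xi_{\gamma,i}$ and $N_{\beta,i}\lhd N_{\gamma,i}$.

By Theorem 2.3, $\mathcal A_i$ contains an edge of some $G^i_c$. Hence $A$ contains an edge of $H_{i,c}$. ∎

## 4. Proof of part (a)

Assume that $\lambda<\aleph_\lambda$. Let $\sigma$ be the cardinality of the set of infinite cardinals below $\lambda$. Then $\theta\le\sigma<\lambda$. For $\lambda=\aleph_\omega$ we have $\theta=\sigma=\aleph_0$.

We need three lemmas. The first is standard, and for $\lambda=\aleph_\omega$ it is immediate from F1.

**Lemma 4.1.** *There is an increasing sequence $\langle\mu_i:i<\theta\rangle$ of regular cardinals, cofinal in $\lambda$, such that $\mu_0>\sigma$ and $\prod_i\mu_i^+$ has a dominating subset of size $\lambda^+$.*

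*Proof.* For regular $\rho$ with $\sigma<\rho<\lambda$, let
$$\mathfrak a_\rho=\{\mu^+:\rho\le\mu<\lambda,\ \mu\text{ regular}\}.$$
This set is progressive. We show by induction that every regular $\chi$ with $\rho<\chi\le\lambda^+$ belongs to $\operatorname{pcf}(\mathfrak a_\rho)$.

Every limit cardinal up to $\lambda$ has cofinality at most $\sigma$, so $\chi$ is a successor cardinal. If its predecessor is regular, then $\chi\in\mathfrak a_\rho$. Otherwise, by F1, $\chi\in\operatorname{pcf}(\mathfrak c)$ for a set $\mathfrak c$ of at most $\sigma$ regular cardinals in the interval $(\rho,\chi)$. The induction hypothesis and F2 then give $\chi\in\operatorname{pcf}(\mathfrak a_\rho)$.

In particular, $\lambda^+\in\operatorname{pcf}(\mathfrak a_\rho)$ for every such $\rho$. Apply F3 to $\mathfrak a=\mathfrak a_{\sigma^+}$ and $\lambda^+$, obtaining $\mathfrak b$. If $\mathfrak b$ were bounded in $\lambda$, then $\mathfrak a\setminus\mathfrak b$ would contain some $\mathfrak a_\rho$, contradicting $\lambda^+\notin\operatorname{pcf}(\mathfrak a\setminus\mathfrak b)$. So we may let $\langle\mu_i^+:i<\theta\rangle$ enumerate a cofinal subset of $\mathfrak b$ of order type $\theta$. ∎

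Let $\Omega$ consist of $0$, $1$, and all finite ordinal products of infinite cardinals below $\lambda$. Then $|\Omega|\le\sigma$.

**Lemma 4.2.** *Every well-ordered set of order type $\ell<\lambda$ can be partitioned into countably many pieces so that each piece $K$ satisfies $\operatorname{otp}(K)\le o\le\ell$ for some $o\in\Omega$.*

*Proof.* We partition the ordinal $\ell$, by induction on $\ell$. All arithmetic is ordinal arithmetic. If $\ell$ is finite, use singletons. Otherwise let $\rho=|\ell|$. If $\ell\ge\rho^\omega$, use F5 and make the pieces disjoint.

In the remaining case, write $\ell=\rho^n\cdot q+r$ with $1\le n<\omega$, $0<q<\rho$ and $r<\rho^n$. Both $q$ and $r$ are smaller than $\ell$. Partition the final segment of type $r$ by the induction hypothesis.

The rest of $\ell$ consists of $q$ consecutive blocks of type $\rho^n$. Partition $q$ by the induction hypothesis. For each piece $Q$ of $q$, let the union of the blocks indexed by $Q$ be a piece of $\ell$. If $\operatorname{otp}(Q)\le o\le q$ with $o\in\Omega$, this union has order type
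$$\rho^n\cdot\operatorname{otp}(Q)\le\rho^n\cdot o\le\ell,$$
and $\rho^n\cdot o\in\Omega$. ∎

**Lemma 4.3.** *In the setting of Section 2, let $N\subseteq N'$ be walk-closed and let $E$ be a club. Then $\operatorname{otp}L(N,E)\le\operatorname{otp}L(N',E)$. The inequality is strict if $E\cap S$ meets the interval $(\max N,\max N']$.*

*Proof.* For $\delta\in L(N,E)$, choose $\epsilon_\delta\in E\cap S$ with $\pi_N(\epsilon_\delta)=\delta$, and put $\varphi(\delta)=\pi_{N'}(\epsilon_\delta)$. If $\delta<\delta'$ are in $L(N,E)$, then
$$\varphi(\delta)\le\delta<\epsilon_{\delta'}\le\varphi(\delta').$$
So $\varphi$ is a strictly increasing map into $L(N',E)$, and its values are at most $\max N$. Under the extra hypothesis, $L(N',E)$ also has an element above $\max N$. ∎

Fix $\langle\mu_i:i<\theta\rangle$ as in Lemma 4.1, and a dominating family $\{f_\gamma:\gamma<\lambda^+\}\subseteq\prod_i\kappa_i$. Fix $\langle a_\gamma:\gamma<\lambda^+\rangle$ as in F4. Apply Lemma 3.1 with these sets $a_\gamma$ and with $X_{\gamma,i}=\{f_\gamma(i)\}$. By Proposition 3.2, the next theorem completes the proof of part (a).

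**Theorem 4.4.** *There are functions $t_{\gamma,i}:N_{\gamma,i}\to\omega$ satisfying (G).*

*Proof.* For a sequence $\bar E=\langle E_i:i<\theta\rangle$ of clubs $E_i\subseteq\kappa_i$, put
$$\ell^{\bar E}_\gamma(i)=\operatorname{otp}L(N_{\gamma,i},E_i).$$
Write $\bar E\subseteq\bar E'$ for inclusion at every coordinate. In that case $L(N_{\gamma,i},E_i)\subseteq L(N_{\gamma,i},E'_i)$ for all $i$, so $\ell^{\bar E}_\gamma\le\ell^{\bar E'}_\gamma$ pointwise. By (A2) and Lemma 4.3,
$$\beta\le\gamma\ \Longrightarrow\ \ell^{\bar E}_\beta\le^*\ell^{\bar E}_\gamma. \tag{2}$$

**Step 1: stabilizing the order types.** We claim that there is $\bar E^*$ such that, for every $\bar E\subseteq\bar E^*$, the equality $\ell^{\bar E}_\gamma=\ell^{\bar E^*}_\gamma$ holds for unboundedly many $\gamma<\lambda^+$.

Suppose not. Build a decreasing sequence $\langle\bar E^j:j<\theta^+\rangle$, taking intersections at limit stages, so that for each $j$,
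$$\ell_\gamma^{\bar E^{j+1}}\ne\ell_\gamma^{\bar E^j}\quad\text{for all sufficiently large }\gamma.$$
The intersections are clubs because $\theta<\kappa_i$. Since $\theta^+<\lambda^+$, a single $\gamma$ is sufficiently large for every $j$. For each $j$ there is then $i<\theta$ with $\ell_\gamma^{\bar E^{j+1}}(i)<\ell_\gamma^{\bar E^j}(i)$. One $i$ occurs for infinitely many $j$, which gives an infinite decreasing sequence of ordinals. This proves the claim.

**Step 2: defining the functions.** Fix such an $\bar E^*$ and write $\ell^*_\gamma=\ell^{\bar E^*}_\gamma$. Partition each set $L(N_{\gamma,i},E^*_i)$ as in Lemma 4.2, and index the pieces by natural numbers. Let $t_{\gamma,i}$ send each element of this set to the index of its piece. Put $t_{\gamma,i}=0$ on the rest of $N_{\gamma,i}$.

Suppose that (G) fails for some $\bar E$. It still fails after the clubs are shrunk, so we may assume $\bar E\subseteq\bar E^*$. Write $\ell_\gamma=\ell^{\bar E}_\gamma$.

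There is an unbounded $A\subseteq\lambda^+$ such that, for each $\gamma\in A$ and almost all $i$, the function $t_{\gamma,i}$ is constant on $L(N_{\gamma,i},E_i)$. That set is then empty or contained in a single piece. Therefore
$$\gamma\in A\ \Longrightarrow\ \text{for almost all }i\text{ there is }o\in\Omega\text{ with }\ell_\gamma(i)\le o\le\ell^*_\gamma(i). \tag{3}$$
By Step 1, the set $B=\{\gamma<\lambda^+:\ell_\gamma=\ell^*_\gamma\}$ is also unbounded.

**Step 3: interleaving with $\Omega$.** We claim that for each $\alpha<\lambda^+$ there is $F(\alpha)<\lambda^+$ such that
$$\beta\ge F(\alpha)\ \Longrightarrow\ \text{for almost all }i\text{ there is }o\in\Omega\text{ with }\ell_\alpha(i)<o\le\ell_\beta(i). \tag{4}$$

Let $g(i)$ be the least element of $E_i\cap S_i$ above $\max N_{\alpha,i}$. Choose $\alpha'$ with $g<^*f_{\alpha'}$, and then choose $\gamma\in A$ above $\alpha$ and $\alpha'$. By (A1) and (A2), for almost all $i$,
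$$N_{\alpha,i}\subseteq N_{\gamma,i}\quad\text{and}\quad g(i)<f_{\alpha'}(i)\le\max N_{\gamma,i}.$$
So $\ell_\alpha<^*\ell_\gamma$ by Lemma 4.3.

Let $F(\alpha)$ be an element of $B$ above $\gamma$. For $\beta\ge F(\alpha)$, (2) gives
$$\ell^*_\gamma\le^*\ell^*_{F(\alpha)}=\ell_{F(\alpha)}\le^*\ell_\beta .$$
Together with $\ell_\alpha<^*\ell_\gamma$ and (3), this proves (4).

**Step 4: the contradiction.** By F4, choose $\epsilon<\lambda^+$ closed under $F$, and a cofinal $x\subseteq\epsilon$ of order type $\sigma^+$ whose proper initial segments all belong to $\{a_\alpha:\alpha<\epsilon\}$.

Let $\beta\in x$. Choose $\alpha<\epsilon$ with $a_\alpha=x\cap\beta$, and choose $\beta'\in x$ above $F(\alpha)$. By (4), there are $i_\beta<\theta$ and $o_\beta\in\Omega$ with
$$\ell_\alpha(i_\beta)<o_\beta\le\ell_{\beta'}(i_\beta).$$
By (A3) and Lemma 4.3, $\ell_\gamma\le\ell_\alpha$ pointwise for every $\gamma\in x\cap\beta$. Hence
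$$\ell_\gamma(i_\beta)<o_\beta\le\ell_{\beta'}(i_\beta)\qquad\text{for all }\gamma\in x\cap\beta. \tag{5}$$

Since $|\theta\times\Omega|\le\sigma$, the pair $(i_\beta,o_\beta)$ takes one value $(i,o)$ on an unbounded subset of $x$. Choose $\beta_0$ in this subset, and then $\beta_1$ in it with $\beta_1>\beta_0'$.

Applying (5) to $\beta_0$ gives $o\le\ell_{\beta'_0}(i)$. Applying (5) to $\beta_1$, with $\gamma=\beta'_0$, gives $\ell_{\beta'_0}(i)<o$. This contradiction proves (G). ∎

This proves part (a), and in particular $\aleph_{\omega+1}\nrightarrow(\aleph_{\omega+1},(3)_{\aleph_0})^2$.

## 5. Proof of part (b), and the remaining case

Assume that $\operatorname{pp}(\lambda)=\lambda^+$. Let $\langle\mu_i:i<\theta\rangle$ be any increasing sequence of regular cardinals above $\theta$ that is cofinal in $\lambda$, and put $\kappa_i=\mu_i^+$.

Both $\prod_i\kappa_i$ and $\prod_i\mu_i$ have dominating subsets of size $\lambda^+$. To see this, let $\mathfrak a$ be either of the two sets of cardinals. Since $\operatorname{pp}(\lambda)=\lambda^+$, every ultrafilter on $\mathfrak a$ that contains all tails gives an ultraproduct of cofinality $\lambda^+$. So the set $\mathfrak b$ given by F3 for $\lambda^+$ contains a tail of $\mathfrak a$, which suffices.

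Fix such dominating families. Let $\langle(f_\gamma,g_\gamma):\gamma<\lambda^+\rangle$ list all pairs with $f_\gamma$ in the family for $\prod_i\kappa_i$ and $g_\gamma$ in the family for $\prod_i\mu_i$. Apply Lemma 3.1 with
$$X_{\gamma,i}=R^i_{f_\gamma(i),\,g_\gamma(i)},\qquad a_\gamma=\emptyset .$$
Split each $S_i$ into two disjoint stationary sets $S^0_i$ and $S^1_i$. Let $t_{\gamma,i}$ be the characteristic function of $S_i^1$, restricted to $N_{\gamma,i}$.

To verify (G), let clubs $E_i\subseteq\kappa_i$ be given. Choose $\epsilon^j_i\in E_i\cap S^j_i$ for $j<2$. Choose $f$ in the first family with $\epsilon^0_i,\epsilon^1_i<f(i)$ for almost all $i$. Then choose $g$ in the second family with
$$e^i_{f(i)}(\epsilon^0_i),\ e^i_{f(i)}(\epsilon^1_i)<g(i)\qquad\text{for almost all }i.$$

Let $(f,g)=(f_\beta,g_\beta)$. By (A1) and (A2), for every $\gamma\ge\beta$ and almost all $i$, both $\epsilon_i^0$ and $\epsilon^1_i$ belong to $N_{\gamma,i}$. They therefore belong to $L(N_{\gamma,i},E_i)$, and $t_{\gamma,i}$ takes different values on them. So (G) holds, and Proposition 3.2 gives $(*)_\lambda$. The Main Theorem is proved. ∎

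**Corollary 5.1.** *If $(*)_\lambda$ fails for some singular cardinal, then the least such $\lambda$ satisfies $\lambda=\aleph_\lambda$, $\operatorname{pp}(\lambda)>\lambda^+$ and $\operatorname{cf}\lambda=\omega$.*

*Proof.* The first two assertions follow from the Main Theorem. For the third we use the lifting argument of [6, §1].

Suppose that $\theta=\operatorname{cf}\lambda>\omega$. By F1 there is a scale $\langle f_\gamma:\gamma<\lambda^+\rangle$ in $\prod_{\rho\in C}\rho^+$, where $C\subseteq\lambda$ is a club of order type $\theta$. Passing to the limit points of $C$ above $\theta$, we may assume that each $\rho\in C$ is singular of cofinality less than $\theta$. By minimality, $(*)_\rho$ holds for every $\rho\in C$.

Pull back the witnessing graphs along the maps $\gamma\mapsto f_\gamma(\rho)$. This gives $\theta$ triangle-free graphs on $\lambda^+$. If $A\subseteq\lambda^+$ is unbounded, then $\{f_\gamma(\rho):\gamma\in A\}$ is unbounded in $\rho^+$ for some $\rho\in C$. So $A$ contains an edge of one of these graphs. Thus $(*)_\lambda$ holds, a contradiction. ∎
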